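\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\Zl}{\overline{\mathbb Z}_\ell}
\newcommand{\Fl}{\overline{\mathbb F}_\ell}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\As}{As}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\dv}{div}

\title[Modular reducibility points for classical groups]{Reducibility points for modular cuspidal representations of $p$-adic classical groups}
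\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a symplectic, split odd special orthogonal or quasi-split unitary group over a $p$-adic field, and let $\ell$ be any prime other than $p$. We determine which representations of $G$, parabolically induced from a cuspidal $\Fl$-representation of a maximal Levi subgroup, are reducible. The cuspidal representation need not be supercuspidal and need not lift to characteristic zero. For odd $\ell$ we deduce that the reducibility points are half-integral, with the parity known from the complex case. We also obtain a modular version of M\oe glin's theorem on Jordan blocks: the semisimple parameter of a cuspidal $\Fl$-representation is a sum of Jordan blocks without gaps and of a representation that is stable under the cyclotomic twist. The proofs count the poles and zeros of the Harish-Chandra $j$-function modulo $\ell$.
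\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

This paper computes the cuspidal reducibility points of $p$-adic classical groups, for representations with coefficients in $R=\Fl$, where $\ell\neq p$. A classical group will be a symplectic group, a split odd special orthogonal group or a quasi-split unitary group, over a finite extension $F$ of $\mathbb Q_p$. Its maximal Levi subgroups have the form $\GL_k(E)\times H$, where $H$ is a smaller group of the same kind and $E$ is $F$ or a quadratic extension of $F$. Given irreducible cuspidal representations $\rho$ of $\GL_k(E)$ and $\pi$ of $H$, the problem is to decide whether the parabolically induced representation $\rho\rtimes\pi$ is reducible.

For complex coefficients the answer is known. Write $\nu=|\det|_E$ and suppose that $\rho$ is (conjugate) self-dual. By \cite{Sil} there is a unique $s_\rho\geq0$ for which $\rho\nu^{s_\rho}\rtimes\pi$ is reducible, and by \cite{Sha} it equals $0$, $\frac12$ or $1$ when $\pi$ is generic. That $s_\rho$ always lies in $\frac12\Z$ was part of the basic assumption behind the classification of discrete series in \cite{MT}. It was proved by M\oe glin, who also showed that the numbers $s_\rho$ encode the Langlands parameter of $\pi$, see \cite{Moe}. These numbers give the parameters of the Hecke algebras of Bernstein blocks \cite{Hei}.

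Over $R$, the analogous problem for general linear groups and their inner forms is solved, see \cite{Vig1,MS1}. For classical groups, the cuspidal representations were constructed in \cite{KS} when $p\neq2$, and the unramified group $\mathrm U(2,1)$ was treated in \cite{Kur}. For banal $\ell$ one can lift to characteristic zero \cite{DHKM2,Dro}. As far as we know, the problem was open for the remaining primes. There a cuspidal representation may have no lift, and it may be a subquotient of a parabolically induced representation. Moreover, the arguments with unitary representations that locate $s_\rho$ in the complex case are not available.

Our answer is phrased in terms of Weil groups. Vign\'eras \cite{Vig2} attaches to $\rho$ a semisimple $R$-representation $\phi_\rho$ of $W_E$, which is irreducible exactly when $\rho$ is supercuspidal. The representation $\pi$ is a constituent of the reduction of some irreducible $\ell$-adic representation, in general not a cuspidal one. We call the reduction $\phi_\pi$ of the semisimple Langlands parameter of any such representation \emph{a parameter of $\pi$} (Definition \ref{def:par}). Let $\epsilon=\pm1$ be the sign of the parameters of $H$, so $\epsilon=1$ if they are (conjugate) orthogonal and $\epsilon=-1$ if they are (conjugate) symplectic. For odd $\ell$ and an irreducible $R$-representation $\phi$ of $W_E$, we put $e_\eta(\phi)=1$ if $\phi$ is self-dual of sign $\eta$, and $e_\eta(\phi)=0$ otherwise. We denote multiplicities in semisimplifications by $[\ :\ ]$, and the two Asai representations by $\As^{\pm}$. When $E=F$, these are the symmetric and the exterior square.

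\begin{thm}\label{thm:A}
Let $\rho$ and $\pi$ be irreducible cuspidal $R$-representations of $\GL_k(E)$ and $H$, and let $\phi_\pi$ be any parameter of $\pi$.
\begin{enumerate}
\item[(a)] Suppose that $\ell$ is odd and $\rho$ is supercuspidal. Then the integer
\begin{align*}
d(\rho,\pi)={}&[\phi_\pi:\phi_\rho\nu]+[\phi_\pi:\phi_\rho\nu^{-1}]-2[\phi_\pi:\phi_\rho]\\
&+2e_{\epsilon}(\phi_\rho)+e_{-\epsilon}(\phi_\rho\nu^{1/2})+e_{-\epsilon}(\phi_\rho\nu^{-1/2})
\end{align*}
is non-negative, and $\rho\rtimes\pi$ is reducible if and only if $d(\rho,\pi)>0$.
\item[(b)] Suppose that $\ell$ is odd and $\rho$ is not supercuspidal. Then $\rho\rtimes\pi$ is reducible if and only if $\rho$ is self-dual and $[\As^{-\epsilon}\phi_\rho:1]\leq[\As^{-\epsilon}\phi_\rho:\nu_F]$.
\item[(c)] Suppose that $\ell=2$. Then $\rho\rtimes\pi$ is reducible if and only if $\rho$ is self-dual.
\end{enumerate}
\end{thm}

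The inequalities $d(\rho,\pi)\geq0$ strongly restrict both $\phi_\pi$ and the reducibility points. Assume that $\ell$ is odd, and let $\mathcal S$ be the set of isomorphism classes of self-dual supercuspidal $R$-representations of the groups $\GL_k(E)$, $k\geq1$. Every $\rho\in\mathcal S$ has exactly one other self-dual unramified twist, which we call $\rho^-$. For an integer $a\geq1$ we put $S_a=\nu^{(a-1)/2}\oplus\nu^{(a-3)/2}\oplus\cdots\oplus\nu^{(1-a)/2}$.

\begin{thm}\label{thm:B}
Let $\ell$ be odd and let $\pi$ be an irreducible cuspidal $R$-representation of $H$. There are numbers $s_\rho\in\frac12\Z_{\geq0}$, for $\rho\in\mathcal S$, with the following properties.
\begin{enumerate}
\item[(a)] $s_\rho$ is an integer if and only if $\phi_\rho$ has sign $\epsilon$.
\item[(b)] For an unramified character $\chi$, the representation $\rho\chi\rtimes\pi$ is reducible if and only if $\rho\chi$ is isomorphic to one of $\rho\nu^{\pm s_\rho}$, $\rho^-\nu^{\pm s_{\rho^-}}$.
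\item[(c)] Every parameter of $\pi$ has the form
\[
\phi_\pi\cong\kappa\oplus\bigoplus_{\rho\in\mathcal S}\ \bigoplus_{\substack{1\leq a\leq 2s_\rho-1\\ a\equiv 2s_\rho-1\bmod 2}}\phi_\rho\otimes S_a,
\qquad\text{with }\kappa\otimes\nu\cong\kappa.
\]
\end{enumerate}
\end{thm}

For complex representations the same statement holds with $\kappa=0$, and that is M\oe glin's theorem. Over $R$ the character $\nu$ has finite order. Hence $\kappa$ can be nonzero, and the two pairs of points in (b) can lie in the same $\nu$-orbit or even coincide. We do not decide which representations $\kappa$ actually occur.

The proofs go as follows. The composition of the intertwining operators for two opposite parabolic subgroups is a rational function $j$ of an unramified twist of $\rho$. Over $R$ it was introduced by Dat \cite{Dat1}, who studied its behaviour under reduction and its relation with reducibility. In Section \ref{sec:operators} we find a variable $z$, in general a purely inseparable power of the obvious one, such that for self-dual $\rho$ the function $(z-z^{-1})^2j$ is a Laurent polynomial whose zeros are exactly the reducibility points. This is the only step that uses the cuspidality of $\pi$. In Section \ref{sec:divisor} we compute the divisor of $j$ from a non-cuspidal $\ell$-adic representation, whose $j$-function can have many poles. Nearly all of them must cancel modulo $\ell$, and since $j$ has as many zeros as poles, only four zeros are left for $(z-z^{-1})^2j$. A count of this kind was used by Flikkema and Solleveld \cite{FS} to prove Silberger's formula for complex representations of covering groups. They locate the remaining points with Hermitian forms. We locate them by solving a difference equation on the orbits of $\nu$.

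Related work includes the construction of Langlands--Shahidi $\gamma$-factors with general coefficients \cite{GK}. For finite classical groups, parameters of modular Hecke algebras were studied in \cite{GHM} and, by means of categorical actions, in \cite{DVV}.

As an application we obtain a modular form of M\oe glin's dimension formula (Corollary \ref{cor:dim}). Our results also give a test, which only involves the parameter, to show that the reduction of an $\ell$-adic representation has no cuspidal constituent (Example \ref{ex:St}).

\section{Notation}

\noindent
$F$: finite extension of $\mathbb Q_p$\\
$H$: $\mathrm{Sp}_{2n}(F)$, split $\mathrm{SO}_{2n+1}(F)$ or quasi-split $\mathrm U_n(E/F)$, with $n\geq0$\\
$E$: equal to $F$ in the first two cases; $c$ generates $\mathrm{Gal}(E/F)$\\
$(N,\epsilon)$: respectively $(2n+1,1)$, $(2n,-1)$ and $(n,(-1)^{n-1})$\\
$G$: the group of the same kind with maximal Levi subgroup $M=\GL_k(E)\times H$\\
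$P,\bar P$: the two parabolic subgroups of $G$ with Levi factor $M$\\
$w$: an element of $G$ which swaps $P$ and $\bar P$ and acts on $M$ by $(g,h)\mapsto({}^tc(g)^{-1},h)$\\
$v:M\to\Z$: the map $(g,h)\mapsto\mathrm{val}_E(\det g)$, with kernel $M^1$\\
$I_P^G,r_P^G$: normalized parabolic induction and restriction; $\rho\rtimes\pi=I_P^G(\rho\boxtimes\pi)$\\
$q_K,W_K,I_K,\Fr$: residual cardinality, Weil group, inertia group and a geometric Frobenius element of $K\in\{E,F\}$\\
$\chi_x$: the unramified character $x^{v}$ of $M$ or $\GL_k(E)$, or that of $W_K$ with $\Fr\mapsto x$\\
$\nu_K=\chi_{1/q_K}$ and $\nu=\nu_E$\\
$R=\Fl$: the residue field of $\Zl$, where $\ell\neq p$\\
$\red$: semisimplified reduction of an integral $\Ql$-representation\\
$f\sim g$: the quotient $f/g$ is a nonzero constant times a power of the variable

\medskip
All representations are smooth. We fix an isomorphism $\mathbb C\cong\Ql$. It provides square roots of $q_K$ in $\Zl$ and in $R$, and the local Langlands correspondence over $\Ql$. A representation is cuspidal if all its proper Jacquet modules vanish. An irreducible representation is supercuspidal if it is not a subquotient of a representation induced from an irreducible representation of a proper Levi subgroup.

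For a representation $\rho$ of $\GL_k(E)$ we put $\rho^*(g)=\rho({}^tc(g)^{-1})$, so that $w(\rho\boxtimes\pi)\cong\rho^*\boxtimes\pi$. For a representation $\phi$ of $W_E$ we put $\phi^*=(\phi^c)^\vee$. Self-dual always means invariant under $*$. If $E\neq F$, then $\As^\pm\phi$ are the Asai representations of $W_F$ \cite[\S7]{GGP}. If $E=F$, then $\As^+=\mathrm{Sym}^2$ and $\As^-=\bigwedge^2$. In all cases
\begin{equation}\label{eq:twist}
\As^\pm(\phi\chi_x)\cong(\As^\pm\phi)\chi_X,\qquad \As^\pm(\phi\nu^{1/2})\cong(\As^\pm\phi)\nu_F,
\end{equation}
where $X=x$ if $E/F$ is unramified quadratic and $X=x^2$ otherwise. Over a field of characteristic other than $2$,
\begin{equation}\label{eq:As}
\As^+\phi\oplus\As^-\phi\cong\Ind_{W_E}^{W_F}(\phi\otimes\phi^c).
\end{equation}
So for irreducible $\phi$, the left hand side has nonzero $W_F$-invariants if and only if $\phi$ is self-dual. They then lie in $\As^\eta\phi$ for exactly one $\eta$, the sign of $\phi$. The contragredient $\phi^\vee$ has the same sign.

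\section{Intertwining operators modulo \texorpdfstring{$\ell$}{l}}\label{sec:operators}

The goal of this section is to express the reducibility of $\rho\rtimes\pi$ in terms of the function $j$. We start by collecting the general results that we use.

\begin{thm}\label{thm:known}
The following hold for connected reductive groups over $F$.
\begin{enumerate}
\item[(a)] Over $R$, the functor $I_P^G$ is right adjoint to $r_P^G$ and left adjoint to $r_{\bar P}^G$.
\item[(b)] Let $\sigma$ be an irreducible representation of a Levi subgroup, over $R$ or $\Ql$. The parabolic induction of its twist by the generic unramified character is absolutely irreducible.
\item[(c)] Every irreducible $R$-representation is a constituent of $\red(\tilde\pi)$ for some integral irreducible $\Ql$-representation $\tilde\pi$. The cuspidal support of such a $\tilde\pi$ is integral.
\end{enumerate}
\end{thm}

For (a) see \cite{DHKM1}. For (b) and (c) see \cite[Theorem 5.1 and \S6]{Dat1} and also \cite{DHKM1}. The results of \cite{Dat1} assume the existence of a discrete cocompact subgroup, which holds over $F$ by \cite{BH}. Since $P$ and $\bar P$ are conjugate, part (a) implies:
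\begin{equation}\label{eq:nocusp}
\parbox{0.8\textwidth}{if $V$ is a nonzero subrepresentation or quotient of $I_P^G(\sigma)$ or of $I_{\bar P}^G(\sigma)$, then $r_P^G(V)\neq0$ and $r_{\bar P}^G(V)\neq0$.}
\end{equation}

\subsection{The function \texorpdfstring{$j$}{j} and its reduction}

We recall the algebraic construction of intertwining operators from \cite[\S IV.1]{Wal} and \cite[\S7]{Dat1}. For a representation $\sigma$ of $M$ over a commutative $\Zl$-algebra, put $Y(\sigma)=r_{\bar P}^GI_P^G(\sigma)$. The geometric lemma holds in this generality \cite[\S2]{Dat2}. It gives a functorial filtration of $Y(\sigma)$ with graded pieces
\begin{equation}\label{eq:cells}
I^M_{M\cap uPu^{-1}}\bigl(u\cdot r^M_{M\cap u^{-1}\bar Pu}(\sigma)\bigr),\qquad u\in W_M\backslash W_G/W_M,
\end{equation}
where $W_M\subset W_G$ are the relative Weyl groups. The piece for $u=1$ is a subrepresentation. We identify it with $\sigma$, using a $\Z[1/p]$-valued Haar measure on the unipotent radical of $\bar P$ that gives volume one to some compact open subgroup.

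Let $C$ be $R$ or $\Ql$, let $\sigma$ be an irreducible $C$-representation of $M$, and consider $\sigma\chi_x$ over $C[x^{\pm1}]$. The central element $\zeta=(\varpi_E1_k,1)$ of $M$, with $\varpi_E$ a uniformizer, acts on it by a scalar $\omega x^k$. The group $W_G$ acts by signed permutations, so $v(u^{-1}\zeta u)<k$ for $u\notin W_M$. The Jacquet modules of $\sigma$ have finite length \cite[\S II.5]{Vig1}. Hence \eqref{eq:cells} provides a polynomial
\begin{equation}\label{eq:h}
h(T)=\prod\nolimits_i(T-c_ix^{n_i}),\qquad c_i\in C^\times,\ n_i<k,
\end{equation}
such that $h(\zeta)$ maps $Y(\sigma\chi_x)$ into $\sigma\chi_x$. Over $C(x)$, the map $h(\omega x^k)^{-1}h(\zeta)$ is then the unique $M$-equivariant retraction of $Y(\sigma\chi_x)$ onto $\sigma\chi_x$. By Frobenius reciprocity it corresponds to a nonzero operator
\[
J_{\bar P|P}:I_P^G(\sigma\chi_x)\to I_{\bar P}^G(\sigma\chi_x).
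\]
Exchanging $P$ and $\bar P$ gives $J_{P|\bar P}$. By Theorem \ref{thm:known}.b, the composition $J_{P|\bar P}\circ J_{\bar P|P}$ is a nonzero scalar $j_\sigma\in C(x)$. In characteristic zero $j_\sigma^{-1}$ is, up to a constant, the Harish-Chandra $\mu$-function.

We say that $f\in\Ql(x)$ \emph{reduces to} $\bar f\in R(x)$ if $f=f_1/f_2$ with $f_i\in\Zl[x^{\pm1}]$, $\bar f_2\neq0$ and $\bar f=\bar f_1/\bar f_2$. The next lemma goes back to \cite{Dat1}. We give the proof because we need it for arbitrary constituents.

\begin{lem}\label{lem:red}
Let $\tilde\sigma$ be an integral irreducible $\Ql$-representation of $M$ and let $\sigma$ be a constituent of $\red(\tilde\sigma)$. Then $j_{\tilde\sigma}$ reduces to $j_\sigma$.
\end{lem}
\begin{proof}
Let $L$ be a stable lattice in $\tilde\sigma$ and take $h$ as in \eqref{eq:h} for $\tilde\sigma$. Rescale each factor of $h$ so that its two coefficients lie in $\Zl$ and one of them is a unit. Since $\omega\in\Zl^\times$ and $n_i\neq k$, the element $f=h(\omega x^k)$ has nonzero reduction. The functors in \eqref{eq:cells} are exact, so $Y(L\chi_x)/L\chi_x$ has no $\ell$-torsion, and therefore $h(\zeta)$ annihilates it. By exactness, $h(\zeta)$ also maps $Y(L'\chi_x)$ into $L'\chi_x$ for every subquotient $L'$ of $L$. This defines maps $I_P^G(L'\chi_x)\to I_{\bar P}^G(L'\chi_x)$, functorial in $L'$. For $L'=L$ we get $fJ_{\bar P|P}$, and for $L'=\sigma$ we get $\bar fJ_{\bar P|P}$.

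The same applies in the opposite direction, with some $f'$ in place of $f$. For $L'=L$ the composition of the two maps is the scalar $ff'j_{\tilde\sigma}$. It preserves the invariants of a small open pro-$p$ subgroup in $I_P^G(L\chi_x)$, which form a nonzero free $\Zl[x^{\pm1}]$-module. So it lies in $\Zl[x^{\pm1}]$, and by functoriality its reduction is $\bar f\bar f'j_\sigma$.
\end{proof}

\subsection{The variable \texorpdfstring{$z$}{z}}\label{par:z}

In characteristic zero, $j_\sigma$ is a function of $x^t$, where $t$ is the number of unramified characters that fix $\sigma$. That number is never divisible by $\ell$ over $R$, and we need a different definition of $t$.

Let $\Gamma$ be one of $M$, $\GL_k(E)$, $W_E$, with its surjection $v:\Gamma\to\Z$ and with $\Gamma^1=\ker v$. Let $\sigma$ be an irreducible $C$-representation of $\Gamma$. Then $\sigma|_{\Gamma^1}$ is semisimple of finite length, because either $\sigma$ has finite dimension or $Z(\Gamma)\Gamma^1$ has finite index. Choose a constituent $\sigma^1$. Its stabilizer is $\Gamma_t=v^{-1}(t\Z)$ for some integer $t=t(\sigma)\geq1$. As $\Gamma_t/\Gamma^1$ is infinite cyclic, $\sigma^1$ extends to a representation $\sigma^\circ$ of $\Gamma_t$.

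Let $\mathcal C_\sigma$ be the category of $C$-representations of $\Gamma$ whose restriction to $\Gamma^1$ is a direct sum of conjugates of $\sigma^1$. Let $\theta$ be the generator of $\Gamma_t/\Gamma^1$ with $v(\theta)=t$. Since $\End_{\Gamma^1}(\sigma^1)=C$, Clifford theory gives mutually inverse equivalences
\begin{equation}\label{eq:Clifford}
V\mapsto\Hom_{\Gamma^1}(\sigma^\circ,V),\qquad U\mapsto\Ind_{\Gamma_t}^\Gamma(\sigma^\circ\otimes U)
\end{equation}
between $\mathcal C_\sigma$ and the category of $C[\theta^{\pm1}]$-modules. The representation $\sigma$ corresponds to a one-dimensional module, and we normalize $\sigma^\circ$ so that $\theta$ acts on it by $1$. In particular $\sigma|_{\Gamma^1}$ is a sum of $t$ inequivalent irreducible representations, which $\Gamma$ permutes cyclically.

For a unit $z$ in a commutative $C$-algebra $B$, let $\sigma_z$ correspond to the module $B$ with $\theta=z$. Then $\sigma_z|_{\Gamma^1}\cong\sigma\otimes_CB$ and
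\[
\sigma\chi_x\cong\sigma_z\quad\text{for } z=x^t.
\]
The $\sigma_z$ with $z\in C^\times$ are pairwise inequivalent. They are all the irreducible representations of $\Gamma$ that have a $\Gamma^1$-constituent in common with $\sigma$.

\subsection{Reducibility and the zeros of \texorpdfstring{$j$}{j}}

From now on $\sigma=\rho\boxtimes\pi$ is an irreducible cuspidal $R$-representation of $M$. Thus $t=t(\sigma)=t(\rho)$ and $\sigma_z=\rho_z\boxtimes\pi$. If $\rho^*$ is an unramified twist of $\rho$, then some unramified twist of $\rho$ is self-dual. So up to twisting, the next proposition covers all $\rho$. It should be compared with the corank one results in \cite[\S8]{Dat1}.

\begin{prop}\label{prop:criterion}
The function $j_\sigma$ lies in $R(z)$, where $z=x^t$. Let $z_0\in R^\times$.
\begin{enumerate}
\item[(a)] Suppose that no unramified twist of $\rho$ is self-dual. Then $j_\sigma\in R[z^{\pm1}]$, and $\rho_{z_0}\rtimes\pi$ is reducible if and only if $j_\sigma(z_0)=0$.
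\item[(b)] Suppose that $\rho$ is self-dual. Then $A_\sigma:=(z-z^{-1})^2j_\sigma$ lies in $R[z^{\pm1}]$, and $\rho_{z_0}\rtimes\pi$ is reducible if and only if $A_\sigma(z_0)=0$.
\item[(c)] Suppose that $\rho$ is self-dual and $\ell$ is odd. Then $\rho\rtimes\pi$ is irreducible if and only if $j_\sigma$ has a pole at $z=1$.
\end{enumerate}
\end{prop}
\begin{proof}
We work over $B=R[z^{\pm1}]$. By cuspidality only two of the pieces \eqref{eq:cells} survive, so there is an exact sequence
\begin{equation}\label{eq:ses}
0\to\sigma_z\to Y(\sigma_z)\to w(\sigma_z)\to0.
\end{equation}
Under Frobenius reciprocity, the surjection in \eqref{eq:ses} corresponds to the isomorphism $I_P^G(\sigma_z)\cong I_{\bar P}^G(w(\sigma_z))$ given by translation with $w$. The element $\zeta$ acts on the two outer terms by scalars $\omega z^{k/t}$ and $\omega'z^{-k/t}$. Hence $\zeta-\omega'z^{-k/t}$ is a map $Y(\sigma_z)\to\sigma_z$, which restricts on $\sigma_z$ to multiplication by a nonzero $f\in B$. It follows that $J_{\bar P|P}$ is defined over $R(z)$. The same goes for $J_{P|\bar P}$, so $j_\sigma\in R(z)$.

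Next we observe that \eqref{eq:ses} splits as a sequence of $R$-representations of $M^1$. Indeed $\sigma_z|_{M^1}=\sigma\otimes_RB$. If $g:B\to B$ is an $R$-linear left inverse of multiplication by $f$, then $(1\otimes g)\circ(\zeta-\omega'z^{-k/t})$ is an $M^1$-equivariant retraction. In particular $Y(\sigma_z)|_{M^1}$ is semisimple.

In case (a), the outer terms of \eqref{eq:ses} have no common $M^1$-constituent. The decomposition into $M^1$-isotypic components then splits \eqref{eq:ses}, compatibly with the actions of $M$ and $B$. So $J_{\bar P|P}$ is defined over $B$. Likewise $J_{P|\bar P}$ is defined over $B$, and $j_\sigma\in B$.

In case (b), $w(\sigma^\circ)$ is a constituent of $\sigma|_{M_t}$, so it is $M$-conjugate to $\sigma^\circ$. Hence $w(\sigma_z)\cong\sigma_{z^{-1}}$, and $Y(\sigma_z)$ belongs to $\mathcal C_\sigma$. Under \eqref{eq:Clifford} it corresponds to a free $B$-module $Be_1\oplus Be_2$ with
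\begin{equation}\label{eq:theta}
\theta e_1=ze_1,\qquad\theta e_2=z^{-1}e_2+\beta e_1,\qquad\text{for some }\beta\in B.
\end{equation}
The operator $\theta-z^{-1}$ maps this module into $Be_1$, and it acts on $Be_1$ by $z-z^{-1}$. Therefore $J'=(z-z^{-1})J_{\bar P|P}$ is defined over $B$. The same holds for $J''=(z-z^{-1})J_{P|\bar P}$, and $A_\sigma=J''\circ J'$ lies in $B$.

Now we specialize $z$ to $z_0$ and write $I=I_P^G(\sigma_{z_0})$, $\bar I=I_{\bar P}^G(\sigma_{z_0})$. The Jacquet modules of $I$ and $\bar I$ along $P$ and $\bar P$ have length two, with constituents $\sigma_{z_0}$ and $w(\sigma_{z_0})$.

Assume first that these constituents are inequivalent. This covers case (a), and case (b) with $z_0\neq\pm1$. Both intertwining operators are regular at $z_0$, and they are nonzero there because they come from retractions. If $I$ is irreducible, then $J_{\bar P|P}(z_0)$ is injective. Its cokernel is killed by $r_P^G$, so it vanishes by \eqref{eq:nocusp}. Thus $j_\sigma(z_0)\neq0$. Conversely, if $j_\sigma(z_0)\neq0$, then $I$ embeds in $\bar I\cong I_P^G(w(\sigma_{z_0}))$. For a nonzero subrepresentation $V\subset I$, both $\sigma_{z_0}$ and $w(\sigma_{z_0})$ are then quotients of $r_P^G(V)$. So $r_P^G(I/V)=0$, and $V=I$ by \eqref{eq:nocusp}.

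It remains to treat case (b) with $z_0=\pm1$, where $I\cong\bar I$. By \eqref{eq:theta}, the space
\[
\End_G(I)\cong\Hom_G(I,\bar I)\cong\Hom_M(Y(\sigma_{z_0}),\sigma_{z_0})
\]
has dimension one if $\beta(z_0)\neq0$ and dimension two otherwise. In the second case $I$ is reducible, by Schur's lemma. Conversely, let $V$ be a nonzero proper subrepresentation of $I$. By \eqref{eq:nocusp} we have $r_{\bar P}^G(I/V)\cong\sigma_{z_0}$, which gives a nonzero map $I/V\to\bar I\cong I$. Then $I$ has a nonscalar endomorphism. Hence $I$ is irreducible if and only if $\beta(z_0)\neq0$.

At $z_0$, the operator $\theta-z^{-1}$ kills $e_1$ and sends $e_2$ to $\beta(z_0)e_1$. So it is $\beta(z_0)$ times the surjection in \eqref{eq:ses}, and $J'(z_0)$ is $\beta(z_0)$ times an isomorphism. We conclude that $J'(z_0)$ is an isomorphism if $I$ is irreducible, and is zero otherwise. By symmetry the same is true for $J''(z_0)$. Thus $A_\sigma(z_0)\neq0$ if $I$ is irreducible, while $(z-z_0)^2$ divides $A_\sigma$ if $I$ is reducible. This proves (b). It also proves (c), because $z-z^{-1}$ has a simple zero at $1$ when $\ell$ is odd.
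\end{proof}

\section{The divisor of the \texorpdfstring{$j$}{j}-function}\label{sec:divisor}

In this section we express $j_\sigma$ in terms of parameters and compare the outcome with Proposition \ref{prop:criterion}. Divisors are always taken on the multiplicative group, so the points $0$ and $\infty$ are left out.

\subsection{Gamma factors modulo \texorpdfstring{$\ell$}{l}}

For a finite-dimensional representation $V$ of $W_K$ over a field we put
\[
\mathcal P(V)=\det(1-\Fr\mid V^{I_K}),\qquad\gamma(V)=\mathcal P(V)/\mathcal P(V^\vee\nu_K).
\]
We only use $\gamma$ after twisting with an indeterminate unramified character, so that the denominator is nonzero. In characteristic zero, $\gamma(V\chi_X)$ is the usual $\gamma$-factor with $X=q_K^{-s}$, up to a monomial. The following facts are standard, see \cite[\S6]{Del}.

\begin{lem}\label{lem:gamma}
\begin{enumerate}
\item[(a)] Let $V$ be a representation of $W_K$ over $C\in\{R,\Ql\}$. The order of $\gamma(V\chi_X)$ at $X_0\in C^\times$ is $[V\chi_{X_0}:1]-[V\chi_{X_0}:\nu_K]$. In particular, the divisor of $\gamma(V\chi_X)$ has degree zero.
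\item[(b)] If $\tilde V$ is an integral $\Ql$-representation of $W_K$, then $\gamma(\tilde V\chi_X)$ reduces to a function $\bar\gamma$ with $\bar\gamma\sim\gamma(\red(\tilde V)\chi_X)$.
\end{enumerate}
\end{lem}
\begin{proof}
The group $I_K$ has $\ell$-cohomological dimension one, and $H^1(I_K,V)$ is the dual of $(V^\vee\nu_K)^{I_K}$. Hence
\[
\gamma(V\chi_X)\sim\det\bigl(1-X\Fr\mid H^0(I_K,V)\bigr)\big/\det\bigl(1-X\Fr\mid H^1(I_K,V)\bigr),
\]
and the right hand side is multiplicative in short exact sequences. So for (a) we may assume that $V$ is irreducible. If it is ramified, then both sides of the asserted equality are zero. If it is an unramified character, the equality is immediate.

For (b), take a stable lattice $L$ in a model of $\tilde V$ over a finite extension of $\mathbb Q_\ell$, with uniformizer $\lambda$. The modules $H^i(I_K,L)$ are finitely generated. The long exact sequence for multiplication by $\lambda$ shows that the virtual $\Fr$-module $\sum_i(-1)^iH^i(I_K,L/\lambda L)$ is the reduction of $\sum_i(-1)^iH^i(I_K,L[1/\ell])$.
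\end{proof}

\subsection{Parameters}

For a cuspidal $\Ql$-representation $\tilde\rho$ of $\GL_k(E)$, let $\phi_{\tilde\rho}$ be its Langlands parameter. We need the following results of Vign\'eras, see \cite[\S III.5]{Vig1}, \cite{Vig2} and also \cite{MS2}. Part (a) rests on the theory of types from \cite{BK}.

\begin{thm}\label{thm:GL}
Let $\rho$ be an irreducible cuspidal $R$-representation of $\GL_k(E)$.
\begin{enumerate}
\item[(a)] We have $\rho=\red(\tilde\rho)$ for an integral cuspidal $\tilde\rho$. Both $\rho$ and $\tilde\rho$ are compactly induced from the same open subgroup $\mathbf J$, which has a unique maximal compact subgroup $\mathbf J^0$. In both cases the inducing representation is irreducible on $\mathbf J^0$, and its restriction to $\mathbf J^0$ is intertwined only by the elements of $\mathbf J$.
\item[(b)] The representation $\phi_\rho=\red(\phi_{\tilde\rho})$ depends only on $\rho$, and it determines $\rho$. This gives a bijection between the supercuspidal $\rho$ and the irreducible $k$-dimensional $R$-representations of $W_E$.
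\item[(c)] If $\rho$ is not supercuspidal, then $\phi_\rho\nu\cong\phi_\rho$ and $\rho\nu\cong\rho$.
\end{enumerate}
\end{thm}

By construction, $\rho\mapsto\phi_\rho$ commutes with $*$ and with unramified twists. It also respects the integers from Paragraph \ref{par:z}.

\begin{lem}\label{lem:t}
If $\rho$ is supercuspidal, then $t(\rho)=t(\phi_\rho)$.
\end{lem}
\begin{proof}
Write $\Gamma=\GL_k(E)$. By Theorem \ref{thm:GL}.a and Mackey's formula, $\End_{\Gamma^1}(\rho)$ and $\End_{\Gamma^1}(\tilde\rho)$ both have dimension $[\Gamma:\Gamma^1\mathbf J]$. So $t(\rho)=t(\tilde\rho)$. In characteristic zero $t$ counts the unramified characters that fix a representation, so $t(\tilde\rho)=t(\phi_{\tilde\rho})$.

It remains to see that an irreducible $\Ql$-representation $V$ of $I_E$ has irreducible reduction. Let $I'\subset I_E$ be the normal subgroup of pro-order prime to $\ell$ with $I_E/I'\cong\Z_\ell$. Since this quotient is procyclic, $V|_{I'}$ is multiplicity free, and $I_E$ permutes its constituents transitively. These constituents remain irreducible and inequivalent modulo $\ell$, so $\red(V)$ is irreducible.
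\end{proof}

A cuspidal $\Ql$-representation $\pi_0$ of a classical group has a discrete Langlands parameter \cite{Art,Mok,Moe}. We view it as a representation of $W_E\times\mathrm{SL}_2$ and restrict it along $g\mapsto(g,\mathrm{diag}(\nu^{1/2}(g),\nu^{-1/2}(g)))$. The result $\phi_{\pi_0}$ is a sum of representations $\phi_i\otimes S_{a_i}$ with $\phi_i$ irreducible and self-dual. Each $\phi_i$ has finite image, so $\phi_{\pi_0}$ is integral. If $\tilde\pi$ is an irreducible $\Ql$-representation of $H$ with cuspidal support $\tau_1\boxtimes\cdots\boxtimes\tau_r\boxtimes\pi_0$, then its semisimple parameter is
\[
\phi_{\tilde\pi}=\phi_{\pi_0}\oplus\bigoplus\nolimits_i(\phi_{\tau_i}\oplus\phi_{\tau_i}^*).
\]
It is self-dual of dimension $N$. By Theorem \ref{thm:known}.c, it is integral when $\tilde\pi$ is integral.

\begin{defn}\label{def:par}
A parameter of an irreducible $R$-representation $\pi$ of $H$ is a representation $\phi_\pi=\red(\phi_{\tilde\pi})$, where $\tilde\pi$ is an integral irreducible $\Ql$-representation of $H$ such that $\red(\tilde\pi)$ contains $\pi$.
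\end{defn}

Parameters exist by Theorem \ref{thm:known}.c. We will not need to know whether they are unique. For representations $\phi,\phi'$ of $W_E$ we put
\begin{equation}\label{eq:mu}
\mu(\phi,\phi')=\gamma(\phi\chi_x\otimes\phi'^\vee)\,\gamma\bigl((\phi\chi_x)^\vee\otimes\phi'\bigr)\,\gamma\bigl(\As^{-\epsilon}(\phi\chi_x)\bigr)\,\gamma\bigl(\As^{-\epsilon}(\phi\chi_x)^\vee\bigr).
\end{equation}
Our input from characteristic zero is Langlands' formula for the Plancherel measure.

\begin{thm}\label{thm:Plancherel}
Let $\tilde\rho$ be an irreducible cuspidal $\Ql$-representation of $\GL_k(E)$ and let $\tilde\pi$ be any irreducible $\Ql$-representation of $H$. Then $j_{\tilde\rho\boxtimes\tilde\pi}^{-1}\sim\mu(\phi_{\tilde\rho},\phi_{\tilde\pi})$.
\end{thm}

For cuspidal $\tilde\pi$ this follows from \cite[Proposition 2.3.1]{Art} and \cite[Proposition 3.3.1]{Mok}. Since we ignore monomials, it also follows from M\oe glin's description of the complex reducibility points \cite{Moe} together with Silberger's formula \cite{Sil}. The general case reduces to that one and to the case of general linear groups \cite{Sha}, by the multiplicativity of Plancherel measures, see \cite[Appendix B]{GI}.

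\begin{cor}\label{cor:j}
For every parameter $\phi_\pi$ of $\pi$ we have $j_\sigma^{-1}\sim\mu(\phi_\rho,\phi_\pi)$. If no unramified twist of $\rho$ is self-dual, then $j_\sigma\sim1$ and $\rho\rtimes\pi$ is irreducible.
\end{cor}
\begin{proof}
Take $\tilde\rho$ as in Theorem \ref{thm:GL} and $\tilde\pi$ as in Definition \ref{def:par}. By Theorem \ref{thm:Plancherel}, the product $j_{\tilde\rho\boxtimes\tilde\pi}\cdot\mu(\phi_{\tilde\rho},\phi_{\tilde\pi})$ is a monomial. By Lemmas \ref{lem:red} and \ref{lem:gamma}, it reduces to the nonzero function $j_\sigma\cdot\mu(\phi_\rho,\phi_\pi)$, up to a monomial. That proves the first claim. In particular the divisor of $j_\sigma$ has degree zero. In the situation of Proposition \ref{prop:criterion}.a there are no poles, and hence no zeros.
\end{proof}

\subsection{A difference equation}\label{par:diff}

In this paragraph $\ell$ is odd and $\rho$ is supercuspidal. We write $\phi=\phi_\rho$, $t=t(\rho)=t(\phi)$ and $Q^{1/2}=(q_E^{1/2})^t\in R^\times$. Thus $\rho_z$ has parameter $\phi_z$, and $\phi_z\nu^s\cong\phi_{zQ^{-s}}$ for $s\in\frac12\Z$. We record the twists of $\phi$ that occur in $\phi_\pi$ in the effective divisor
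\[
m=\sum\nolimits_{y\in R^\times}[\phi_\pi:\phi_y]\cdot[y].
\]
Let $\Delta$ be the operator on divisors with $\Delta[y]=[yQ]+[yQ^{-1}]-2[y]$. For $\delta=\pm1$ and $s\in\frac12\Z$ we put
\[
D_\delta(s)=[\delta Q^s]+[\delta Q^{-s}].
\]
If $\phi$ is self-dual, then $\phi_z^*\cong\phi_{1/z}$. In that case $m$ is invariant under inversion, and the self-dual twists of $\phi$ are $\phi_1$ and $\phi_{-1}$. We then put $b_\delta=0$ if $\phi_\delta$ has sign $\epsilon$, and $b_\delta=\frac12$ if it has sign $-\epsilon$.

\begin{prop}\label{prop:div}
If no unramified twist of $\rho$ is self-dual, then $\Delta m=0$. If $\rho$ is self-dual, then the divisor of $A_\sigma$ in the variable $z$ is
\begin{equation}\label{eq:div}
\dv A_\sigma=\Delta m+D_+(b_+)+D_-(b_-).
\end{equation}
\end{prop}
\begin{proof}
We compute the four factors in \eqref{eq:mu}. Let $\phi'$ be an irreducible summand of $\phi_\pi$. If it is not an unramified twist of $\phi$, then $\phi$ and $\phi'$ have no common $I_E$-constituent, and $\phi'$ contributes nothing. Suppose that $\phi'=\phi_y$. The space $\End_{I_E}(\phi)$ has a basis of $t$ idempotents, which $\Fr$ permutes cyclically. Therefore
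\begin{equation}\label{eq:P}
\mathcal P(\phi\chi_x\otimes\phi_y^\vee)=1-z/y,\qquad\mathcal P\bigl((\phi\chi_x)^\vee\otimes\phi_y\bigr)=1-y/z.
\end{equation}
It follows that
\[
\gamma(\phi\chi_x\otimes\phi_y^\vee)\,\gamma\bigl((\phi\chi_x)^\vee\otimes\phi_y\bigr)\sim\frac{(z-y)^2}{(z-yQ^{-1})(z-yQ)}.
\]
So the first two factors in \eqref{eq:mu} together have divisor $-\Delta m$.

If no twist of $\phi$ is self-dual, then neither \eqref{eq:As} nor its dual has $I_F$-invariants, and the last two factors equal $1$. Corollary \ref{cor:j} then gives $\Delta m=0$.

Suppose that $\phi$ is self-dual. By \eqref{eq:As} and \eqref{eq:P},
\[
\mathcal P\bigl(\As^+(\phi\chi_x)\bigr)\,\mathcal P\bigl(\As^-(\phi\chi_x)\bigr)=\mathcal P(\phi\chi_{x^2}\otimes\phi^\vee)=(1-z)(1+z).
\]
The polynomial $\mathcal P(\As^\eta(\phi\chi_x))\in R[x]$ has constant term $1$. It vanishes at $x_0$ if and only if $\phi\chi_{x_0}$ is self-dual of sign $\eta$. That condition depends only on $x_0^t$ and holds for at most one $\eta$. Hence, with $\Sigma=\{\delta:b_\delta=\frac12\}$,
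\[
\mathcal P\bigl(\As^{-\epsilon}(\phi\chi_x)\bigr)=\prod\nolimits_{\delta\in\Sigma}(1-\delta z),\qquad
\mathcal P\bigl(\As^{-\epsilon}(\phi\chi_x)^\vee\bigr)=\prod\nolimits_{\delta\in\Sigma}(1-\delta z^{-1}).
\]
Here the second equality is the first one for $\phi^\vee$. By \eqref{eq:twist}, the last two factors in \eqref{eq:mu} together have divisor $\sum_{\delta\in\Sigma}(2[\delta]-D_\delta(\frac12))$. Now apply Corollary \ref{cor:j} and add the divisor $2[1]+2[-1]$ of $(z-z^{-1})^2$.
\end{proof}

By Proposition \ref{prop:criterion}.b, the divisor \eqref{eq:div} is effective. We will deduce the shape of $m$ from this alone. For $s\in b_\delta+\Z_{\geq0}$, consider
\[
m_{\delta,s}=\sum_{u\in s+\Z,\ |u|<s}(s-|u|)\cdot[\delta Q^u].
\]
This divisor records the constituents of $\phi_\delta\otimes(S_{2s-1}\oplus S_{2s-3}\oplus\cdots)$. Taking second differences of the function $u\mapsto\max(s-|u|,0)$ on $s+\Z$, we find
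\begin{equation}\label{eq:stair}
\Delta m_{\delta,s}=D_\delta(s)-D_\delta(b_\delta).
\end{equation}

\begin{lem}\label{lem:comb}
Let $\rho$ be self-dual. There are $s_\pm\in b_\pm+\Z_{\geq0}$ such that
\begin{equation}\label{eq:s}
\dv A_\sigma=D_+(s_+)+D_-(s_-).
\end{equation}
If they are chosen with $s_++s_-$ minimal, then the divisor $m'=m-m_{+,s_+}-m_{-,s_-}$ is effective and invariant under multiplication by $Q$.
\end{lem}
\begin{proof}
By \eqref{eq:div}, the effective divisor $\dv A_\sigma$ has degree four, is invariant under inversion, and has even multiplicities at $1$ and $-1$. So it equals $[y_+]+[y_+^{-1}]+[y_-]+[y_-^{-1}]$ for some $y_\pm\in R^\times$. The divisor $\Delta m$ has degree zero on each coset of $Q^\Z$. Hence $\dv A_\sigma$ and $D_+(b_+)+D_-(b_-)$ have the same degree on each coset. The cosets $O_\delta=\delta Q^{b_\delta+\Z}$ are stable under inversion. Whether or not they coincide, we can therefore choose the labels so that $y_\delta\in O_\delta$. This gives \eqref{eq:s}.

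By \eqref{eq:div}, \eqref{eq:stair} and \eqref{eq:s} we have $\Delta m'=0$. Every coset of $Q^\Z$ is finite. Looking at a point of the coset where the multiplicity of $m'$ is maximal, we see that $m'$ is constant on it.

Let $s_++s_-$ be minimal, and suppose that $m'$ is negative on a coset $O$. As $m$ is effective, $O$ is covered by the supports of $m_{+,s_+}$ and $m_{-,s_-}$. Among the signs $\delta$ with $O_\delta=O$, take one for which $s_\delta$ is largest, and write $s=s_\delta$, $s'=s_{-\delta}$. The point $\delta Q^s$ lies in one of the two supports.

If it lies in the support of $m_{\delta,s}$, then $Q^s=Q^u$ for some $u\in s+\Z$ with $|u|<s$. We can replace $s$ by $|u|$ in \eqref{eq:s}, against the minimality.

Otherwise $\delta Q^s=-\delta Q^u$ for some $u\in s'+\Z$ with $|u|<s'$. Then $O_{-\delta}=O$, so $s'\leq s$. Moreover $-\delta Q^{-s'}=\delta Q^{s-s'-u}$, which yields
\[
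D_\delta(s)=D_{-\delta}(|u|),\qquad D_{-\delta}(s')=D_\delta(|s-s'-u|).
\]
Here $|u|\in b_{-\delta}+\Z$ and $|s-s'-u|\in b_\delta+\Z$. Since $|u|+|s-s'-u|\leq s-s'+2|u|<s+s'$, this also contradicts the minimality.
\end{proof}

\subsection{The reducibility points}

We can now prove the theorems from the introduction.

\begin{proof}[Proof of Theorem \ref{thm:A}]
Suppose first that no unramified twist of $\rho$ is self-dual. Then $\rho\rtimes\pi$ is irreducible by Corollary \ref{cor:j}, in agreement with (b) and (c). In case (a), Proposition \ref{prop:div} shows that $d(\rho,\pi)=0$. So it remains to prove the theorem for the representations $\rho_y$, with $\rho$ self-dual and $y\in R^\times$. Recall that $\rho_y$ is self-dual if and only if $y=\pm1$.

(a) The multiplicity of $[y]$ in the right hand side of \eqref{eq:div} is $d(\rho_y,\pi)$. So this integer is the order of $A_\sigma$ at $y$, and Proposition \ref{prop:criterion}.b gives both claims.

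(b) By Theorem \ref{thm:GL}.c, the representation $\phi_\rho\otimes\phi_\pi^\vee$ is stable under twisting by $\nu$. By Lemma \ref{lem:gamma}.a, the first two factors of $\mu(\phi_\rho,\phi_\pi)$ are monomials. Up to monomials, the last two are the reductions of the corresponding factors for the irreducible representation $\phi_{\tilde\rho}$. Those have zeros and poles only at units $x$ for which $\tilde\rho\chi_x\nu^s$ is self-dual for some $s\in\{0,\pm\frac12\}$. So if $y$ is a zero or a pole of $j_\sigma$, then $\rho_y\nu^s$ is self-dual for such an $s$. Since $\rho\nu\cong\rho$, this means that $\rho_y$ is self-dual. By Proposition \ref{prop:criterion}.b, $\rho_y\rtimes\pi$ is therefore irreducible for $y\neq\pm1$.

For $y=\pm1$ we may replace $\rho$ by $\rho_y$ and assume that $y=1$. The representation $\As^{-\epsilon}\phi_\rho$ is isomorphic to its contragredient, and the map $x\mapsto X$ from \eqref{eq:twist} is unramified because $\ell$ is odd. By Lemma \ref{lem:gamma}.a, the order of $j_\sigma^{-1}$ at $x=1$ is
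\[
2\bigl([\As^{-\epsilon}\phi_\rho:1]-[\As^{-\epsilon}\phi_\rho:\nu_F]\bigr).
\]
By Proposition \ref{prop:criterion}.c, $\rho\rtimes\pi$ is irreducible if and only if this number is positive.

(c) When $\ell=2$, the characters $\nu_E$ and $\nu_F$ are trivial. Lemma \ref{lem:gamma}.a and Corollary \ref{cor:j} give $j_\sigma\sim1$. So the only zero of $A_\sigma$ is $z=1$, which is also the only point where $\rho_z$ is self-dual.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
For each pair $\{\rho,\rho^-\}\subset\mathcal S$, take $(s_\rho,s_{\rho^-})=(s_+,s_-)$ as in Lemma \ref{lem:comb}, with minimal sum. This choice involves only $A_\sigma$, and not the parameter $\phi_\pi$. Property (a) holds by the definition of $b_\pm$. Property (b) follows from \eqref{eq:s} and Proposition \ref{prop:criterion}.b.

For (c), we group the irreducible summands of $\phi_\pi$ into classes of unramified twists. By Theorem \ref{thm:GL}.b, every class of irreducible representations of $W_E$ comes from a supercuspidal $\rho$. If the class has a self-dual member, Lemma \ref{lem:comb} says that its part of $\phi_\pi$ is the sum of the stated blocks for $\rho$ and $\rho^-$ and of a representation that is stable under $\nu$. If it has none, then $\Delta m=0$ by Proposition \ref{prop:div}. As in the proof of Lemma \ref{lem:comb}, the entire part is then stable under $\nu$.
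\end{proof}

\begin{cor}\label{cor:dim}
In the setting of Theorem \ref{thm:B}, let $o$ be the order of $q_E$ in $R^\times$. Then
\[
N-\sum\nolimits_{\rho\in\mathcal S}\lfloor s_\rho^2\rfloor\dim\phi_\rho
\]
is a non-negative multiple of $o$. In particular $s_\rho\in\{0,\frac12\}$ for all but finitely many $\rho$.
\end{cor}
\begin{proof}
The dimension of $S_{2s-1}\oplus S_{2s-3}\oplus\cdots$ is $\lfloor s^2\rfloor$, so the displayed number equals $\dim\kappa$. Taking determinants in $\kappa\otimes\nu\cong\kappa$ gives $\nu^{\dim\kappa}=1$.
\end{proof}

\begin{ex}\label{ex:St}
Let $\ell$ be odd, let $n\geq1$ and write $q=q_F$. Suppose that the reduction of the Steinberg representation of $\mathrm{Sp}_{2n}(F)$ has a cuspidal constituent $\pi$. Then $S_{2n+1}$ is a parameter of $\pi$. For the trivial character $\rho$ of $F^\times$, formula \eqref{eq:div} reads
\[
\dv A_\sigma=[q^{n+1}]+[q^{-n-1}]-[q^n]-[q^{-n}]+2[1]+2[-1].
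\]
This can be effective only if $\ell$ divides $(q^{2n}-1)(q^{2n+1}-1)$, so for the other odd primes there is no cuspidal constituent. If $n=1$ and $\ell\mid q+1$, then $\dv A_\sigma=4[1]$. In that case $s_\rho=0$, $s_{\rho^-}=1$ and $\kappa=1\oplus\nu$, and the trivial character is the only unramified $\chi$ for which $\chi\rtimes\pi$ is reducible.
\end{ex}

\end{document}
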